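\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\pto{\overset{\mathrm p}{\to}}
\newcommand\eps{\varepsilon}
\newcommand\cP{\mathcal P}
\newcommand\cD{\mathcal D}
\renewcommand\theenumi{\roman{enumi}}

\begin{document}

\title{The phase transition in explosive percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C80; 60C05}

\begin{abstract}
In an Achlioptas process, two random edges are offered at each step and a rule selects one of them. The standard model of `explosive percolation' uses the product rule. Its phase transition is known to be continuous, but its evolution has been determined only up to the time $t_b$ at which the susceptibility diverges. Riordan and Warnke conjectured that, for rules depending only on component sizes, the giant component appears at $t_b$.

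We prove this for the product rule, the sum rule and a class containing several other standard rules. We also show that the transition of the product rule has infinite slope: at time $t_b+\eps$, the giant component contains a proportion at least $c\eps^{7/9}$ of the vertices.

For arbitrary size rules the conjecture is false. We construct a rule, selecting one of three edges, whose giant component appears strictly after $t_b$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sintro}

If random edges are added one at a time to an empty graph on $n$ vertices, then a giant component appears after about $n/2$ steps. In 2000, Achlioptas asked what can be achieved if two random edges are offered at each step and only one need be taken. Bohman and Frieze \cite{BF} showed that the giant component can be delayed.

Most later work concerns \emph{size rules}, which see only the sizes of the components containing the offered vertices. A \emph{bounded-size} rule treats all sizes above some constant alike. For these rules, Spencer and Wormald \cite{SW} proved that the giant component appears exactly when the susceptibility diverges; see also Bohman and Kravitz \cite{BK}. (The susceptibility is the expected size of the component of a random vertex.) Riordan and Warnke \cite{RWb} showed that all bounded-size rules have the critical behaviour of the Erd\H os--R\'enyi process. In particular, the giant component grows linearly at first, and at the critical time the proportion of vertices in components of size at least $k$ has order $k^{-1/2}$.

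Much less is known about unbounded rules. The example to keep in mind is the \emph{product rule}, which selects the edge minimizing the product of the sizes of the two components it joins. The simulations of Achlioptas, D'Souza and Spencer \cite{ADS} suggested that its phase transition is discontinuous, and started a large literature on explosive percolation. Riordan and Warnke \cite{RWs,RWc} proved that it is continuous. Numerical work \cite{dCDGM,G} indicates that, for this and similar rules, the giant component grows like a small power of the time since the transition.

The closest rigorous result is also due to Riordan and Warnke \cite{RWe}. For every size rule, they proved that the component sizes have a deterministic limit up to a time $t_b$ at which the susceptibility diverges. They conjectured that a giant component is present at all later times. To our knowledge this has remained open for the product and sum rules. It was not known that either has a sharp threshold, or that the product rule has critical exponents different from the classical ones.

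In this paper
\begin{itemize}
\item we prove the conjecture for the product rule, the sum rule, and a general class of rules that favour small components,
\item we give power-law bounds near the critical time for this class,
\item we show that the giant component emerges with infinite slope for the product rule and for the rules of da Costa, Dorogovtsev, Goltsev and Mendes \cite{dCDGM}, and
\item we disprove the conjecture for general size rules.
\end{itemize}

Our argument resembles the method of Bollob\'as, Janson and Riordan \cite{BJR} for inhomogeneous random graphs. They compare components with a multi-type branching process, whose criticality is decided by an operator norm, and use sprinkling to merge components of large finite size into a giant. If the types are the components of a given graph, then adding random edges gives a kernel of rank 1, whose norm is proportional to the susceptibility; cf.\ \cite[Subsection 16.4]{BJR}.

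For an unbounded rule the two halves of this method do not match, since the rule may reject almost every edge between large components. We close the gap by using sprinkling as an a priori estimate. If the giant component is still a time $\delta$ away, then sprinkling bounds the whole tail of the size distribution. For the product rule, this bound is just strong enough to show that the logarithmic derivative of the norm is $O(1/\delta)$.

The model is defined in Section~\ref{Smodel} and the results are stated in Section~\ref{Sresults}. Section~\ref{Slemmas} contains the branching and sprinkling estimates, and Section~\ref{Sgiant} the main argument. Explicit exponents are obtained in Sections~\ref{Ssusc} and~\ref{Strans}. Section~\ref{Ssum} treats the sum rule and Section~\ref{Scounter} the counterexample; each can be read directly after Section~\ref{Slemmas}. Section~\ref{Sremarks} lists what remains open.

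\section{The model}\label{Smodel}

Fix $\ell\ge3$, and start with the empty graph on $n$ vertices. At each step, vertices $v_1,\dots,v_\ell$ are drawn independently and uniformly at random. Let $x_1,\dots,x_\ell$ be the sizes of their components. An \emph{$\ell$-vertex size rule} selects two distinct indices $i,j$ as a function of $(x_1,\dots,x_\ell)$, and the edge $v_iv_j$ is added. Loops and multiple edges are allowed.

We write $G(t)$ for the graph after $\lfloor tn\rfloor$ steps, and $L_1(t)$ for the size of its largest component. Let $N_k(t)$ and $N_{\ge k}(t)$ be the numbers of vertices in components of size $k$ and of size at least $k$. The \emph{susceptibility} is $S(t):=\sum_k kN_k(t)/n$. Unspecified limits are taken as $n\to\infty$ with all other parameters fixed, and \emph{whp} means with probability tending to 1. We use $\pto$, $o_p$ and $O_p$ in the usual way.

\subsection{The rules}
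When $\ell=2m$, the \emph{offered edges} are $v_1v_2,\dots,v_{2m-1}v_{2m}$. In the following rules $m\ge2$, and ties are broken by position.
\begin{itemize}
\item The rule $\cP_m$ selects the offered edge minimizing $x_{2i-1}x_{2i}$. The \emph{product rule} is $\cP_2$.
\item The \emph{sum rule} has $\ell=4$, and selects the offered edge minimizing $x_{2i-1}+x_{2i}$.
\item The rule $\cD_m$ of \cite{dCDGM} joins the vertex with the smallest component among $v_1,\dots,v_m$ to the vertex with the smallest component among $v_{m+1},\dots,v_{2m}$.
\end{itemize}

\begin{definition}
A size rule is \emph{frugal} if there is a constant $A$ such that the selected pair always satisfies
\begin{equation}\label{frugal}
 x_ix_j\le A(x_1x_2\cdots x_\ell)^{2/\ell}.
\end{equation}
\end{definition}

A minimum is at most a geometric mean, so $\cP_m$ and $\cD_m$ are frugal with $A=1$. So is the rule that joins the two smallest of the $\ell$ components. The sum rule is not frugal.

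\subsection{The subcritical limit}
We shall use the following part of the main theorem of \cite{RWe}.

\begin{theorem}[Riordan and Warnke]\label{TRW}
For every size rule there are a time $t_b\in(0,1]$ and functions $\rho_k$ on $[0,t_b)$, with $\sum_k\rho_k=1$, such that the following hold.
\begin{enumerate}
\item If $t<t_b$, then $N_k(t)/n\pto\rho_k(t)$ for every $k$,
\[
 S(t)\pto\chi(t):=\sum_k k\rho_k(t),
\]
and $L_1(t)=O(\log n)$ whp. Moreover, $\rho_k$ decays exponentially in $k$, uniformly on $[0,t]$.
\item If $t>t_b$, then $S(t)\pto\infty$.
\end{enumerate}
\end{theorem}

For $t<t_b$, let $X=X_t$ be a random variable with $\P(X=k)=\rho_k(t)$. It is stochastically increasing in $t$. Let $Y=Y_t$ and $Z=Z_t$ be the two sizes that the rule selects from $\ell$ independent copies of $X_t$. For every function $\phi$ of at most polynomial growth,
\begin{equation}\label{ode}
 \frac{d}{dt}\E\frac{\phi(X)}{X}=\E\bigl(\phi(Y+Z)-\phi(Y)-\phi(Z)\bigr),
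\end{equation}
and both sides are continuous in $t$.

To see this, suppose first that $\phi$ has finite support. The sum of $\phi(|C|)$ over the components $C$ has bounded increments, so it differs by $o_p(n)$ from its initial value plus the sum of its conditional expected increments. Two of the drawn vertices lie in the same component of bounded size with probability $O(1/n)$. Hence Theorem~\ref{TRW} gives the integrated form of \eqref{ode}. The uniform exponential tails give the general case and the continuity. Taking $\phi(x)=x^2$, we obtain
\begin{equation}\label{chi}
 \chi'=2\E(YZ).
\end{equation}

It will be convenient to describe $X_t$ by its decreasing rearrangement
\[
 q(u)=q_t(u):=\inf\{x\ge0:\P(X_t>x)\le u\},\qquad u>0.
\]
This function is non-increasing and right-continuous, and vanishes for $u\ge1$. If $U$ is uniform on $(0,1)$, then $q(U)$ has the law of $X$. Thus $\chi=\int_0^1q$. Also, $\P(X\ge q(u))>u$ for $u<1$. Set
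\[
 \nu_t(u):=\int_0^u\frac{dv}{q_t(v)},\qquad 0\le u\le1.
\]
If we list the vertices of $G(t)$ component by component, largest first, then the first $\lceil un\rceil$ vertices meet $\nu_t(u)n+o_p(n)$ components.

\section{Main results}\label{Sresults}

\subsection{Existence of the giant component}
We call a size rule \emph{sharp} if for every $t>t_b$ there is a $c>0$ such that $L_1(t)\ge cn$ whp. For a sharp rule we write $t_c$ in place of $t_b$.

\begin{theorem}\label{Tsharp}
Every frugal rule is sharp, and so is the sum rule.
\end{theorem}

Some assumption on the rule is needed.

\begin{theorem}\label{Tcounter}
There are a size rule that selects one of three offered edges, and an $\eps>0$, such that $L_1(t_b+\eps)=o_p(n)$.
\end{theorem}

\subsection{The phase transition}
For frugal rules we obtain power-law bounds below, at and above the critical time.

\begin{theorem}\label{Texp}
For every frugal rule there is a $\gamma>1$ such that
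\begin{equation}\label{gamma}
 (t_c-t)\chi'(t)\le\gamma\chi(t),\qquad 0\le t<t_c.
\end{equation}
Given any such $\gamma$, set
\[
 \alpha:=\frac{\gamma-1}{(\ell-1)\gamma-1}<\frac1{\ell-1},
 \qquad \beta_0:=\frac{\gamma-1}{\ell-2}.
\]
Then there is a $c>0$ such that
\begin{enumerate}
\item $\ell^{-2}(t_c-t)^{-1}\le\chi(t)\le(t_c-t)^{-\gamma}$ for $0\le t<t_c$;
\item $N_{\ge k}(t_c)\ge ck^{-\alpha}n$ whp, for each $k\ge1$;
\item $L_1(t_c+\eps)\ge c\eps^{\beta_0}n$ whp, for each $\eps\in(0,1]$.
\end{enumerate}
\end{theorem}

Since $\alpha<1/2$, no frugal rule has the critical behaviour of a bounded-size rule. For $\cD_2$, the relations between $\alpha$, $\beta_0$ and $\gamma$ have the form of the scaling relations predicted in \cite{dCDGM}.

The next result says that the standard explosive rules have infinite slope at $t_c$.

\begin{theorem}\label{Tslope}
For each of the rules $\cP_m$ and $\cD_m$, $m\ge2$, there are $c>0$ and $\beta<1$ such that, for every $\eps\in(0,1]$, whp
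\[
 L_1(t_c+\eps)\ge c\eps^\beta n.
\]
We may take the following values of $\beta$, and of $\gamma$ in \eqref{gamma}:
\begin{align*}
 &\cP_m: & \gamma&=2\Bigl(\frac m{m-1}\Bigr)^m, & \beta&=\frac{\gamma-1}{(m-1)(\gamma+1)};\\
 &\cD_m,\ m\ge3: & \gamma&=\frac{2m}{m-1}, & \beta&=\frac{m+1}{2(m-1)^2};\\
 &\cD_2: & \gamma&=14/5, & \beta&=9/10.
\end{align*}
\end{theorem}

In particular, for the product rule, $\chi(t)\le(t_c-t)^{-8}$ and whp
\[
 N_{\ge k}(t_c)\ge ck^{-7/23}n,\qquad L_1(t_c+\eps)\ge c\eps^{7/9}n.
\]

\section{Branching and sprinkling lemmas}\label{Slemmas}

The results of this section hold for every size rule. The first is the subcritical branching process bound for a kernel of rank 1. Arguments of this kind appear in \cite{SW,RWe}.

\begin{lemma}\label{Lbranch}
For $t<t_b$ we have $\chi(t)\ge\ell^{-2}(t_b-t)^{-1}$.
\end{lemma}

\begin{proof}
Suppose that $\ell^2s\chi(t)<1$, and condition on $G(t)$. If two vertices are connected in $G(t+s)$, then there are distinct components $C_0,\dots,C_r$ of $G(t)$, the first and last containing the two vertices, and $r$ distinct later steps, the $i$th of which draws a vertex from both $C_{i-1}$ and $C_i$. A given step does so with probability at most $\ell^2|C_{i-1}||C_i|/n^2$. Summing over all choices,
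\[
 \E\bigl(S(t+s)\mid G(t)\bigr)\le\sum_{r\ge0}\bigl(\ell^2(s+1/n)\bigr)^rS(t)^{r+1}.
\]
Thus $S(t+s)=O_p(1)$, and so $t+s\le t_b$.
\end{proof}

The second lemma is the sprinkling argument of \cite{RWc}, with the constant made explicit; see also Friedman and Landsberg \cite{FL}.

\begin{lemma}\label{Lsprinkle}
Let $u,\nu,s,\theta>0$ satisfy $su^\ell\bigl(1-\binom\ell2\theta\bigr)>\nu$. Condition on $G(t)$, and suppose that some set $W$ of at least $un$ vertices meets at most $\nu n+o(n)$ components. Then whp $L_1(t+s)\ge\theta un$.

In particular, if $N_{\ge k}(t)\ge un$, then whp
\begin{equation}\label{sprinkle}
 L_1\bigl(t+2k^{-1}u^{1-\ell}\bigr)\ge un/\ell^2.
\end{equation}
\end{lemma}

\begin{proof}
While $L_1<\theta un$, each step has conditional probability at least $u^\ell\bigl(1-\binom\ell2\theta\bigr)$ of drawing $\ell$ vertices of $W$ from distinct components. Whatever the rule does, such a step reduces the number of components meeting $W$. This can happen at most $\nu n+o(n)$ times, so the first statement follows by comparison with a binomial distribution. For the second, take $\nu=u/k$ and $\theta=\ell^{-2}$.
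\end{proof}

Define
\[
 t_*:=\inf\bigl\{t+\nu_t(u)u^{-\ell}:0\le t<t_b,\ 0<u\le1\bigr\}.
\]
By Lemma~\ref{Lsprinkle} with $\theta$ small, for every $t>t_*$ there is a $c>0$ such that $L_1(t)\ge cn$ whp. Hence $t_b\le t_*$, and \emph{the rule is sharp if $t_*=t_b$}. Taking $t=0$ and $u=1$ shows that $t_*\le1$.

From now on we write $\delta=\delta(t):=t_*-t$. By the definition of $t_*$,
\begin{equation}\label{apriori}
 \nu_t(u)\ge\delta u^\ell,\qquad t<t_b,\quad 0\le u\le1.
\end{equation}
Every non-increasing function $w\ge0$ on $(0,1)$ is a mixture of indicators of initial intervals. For such $w$, \eqref{apriori} therefore gives
\begin{equation}\label{apriori2}
 \delta\int_0^1w(u)\,d(u^\ell)\le\int_0^1\frac{w(u)}{q(u)}\,du.
\end{equation}

\section{The giant component}\label{Sgiant}

In this section we prove Theorem~\ref{Texp} and the frugal case of Theorem~\ref{Tsharp}. Fix a frugal rule. For $t<t_b$, define a mass $\tau$ and a size $K$ by
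\begin{equation}\label{scales}
 K\tau=\chi,\qquad K\tau^{\ell-1}=1/\delta.
\end{equation}
Thus $\tau^{\ell-2}=1/(\chi\delta)$ and $K^{\ell-2}=\chi^{\ell-1}\delta$.

\begin{lemma}\label{Lkey}
There are constants $\gamma<\infty$ and $\eta\in(0,1)$, depending only on $\ell$ and $A$, such that the following hold for all $t<t_b$.
\begin{enumerate}
\item $\delta\chi'\le\gamma\chi$.
\item If $\delta\chi'\ge\chi/\ell$, then $q(\eta\tau)\ge\eta K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q$ is non-increasing, $uq(u)\le\chi$. For the same reason $\nu_t(u)\le u/q(u)$, so $q(u)\le u^{1-\ell}/\delta$ by \eqref{apriori}. By \eqref{scales}, these bounds say that
\begin{equation}\label{envelope}
 q(\tau x)/K\le\min\{x^{-1},x^{1-\ell}\},\qquad x>0.
\end{equation}
Set $J:=\int_0^\infty(q(\tau x)/K)^{2/\ell}\,dx$. By \eqref{chi}, \eqref{frugal} and independence,
\[
 \chi'\le2A\bigl(\E X^{2/\ell}\bigr)^\ell=2AJ^\ell K^2\tau^\ell=2AJ^\ell\chi/\delta.
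\]
By \eqref{envelope} we have $J\le2\ell/(\ell-2)$, which proves (i).

If $q(\eta\tau)<\eta K$, then
\[
 J\le\int_0^\eta x^{-2/\ell}\,dx+\int_0^\infty\min\{\eta,x^{1-\ell}\}^{2/\ell}\,dx.
\]
The right-hand side tends to $0$ with $\eta$. Thus $2AJ^\ell<1/\ell$ if $\eta$ is small enough, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsharp} for frugal rules]
If $t_*>t_b$, then $\chi'/\chi$ is bounded on $[0,t_b)$ by Lemma~\ref{Lkey}(i). Hence $\chi$ is bounded, contradicting Lemma~\ref{Lbranch}. So $t_*=t_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Texp}]
We now know that $\delta=t_c-t$, so \eqref{gamma} is Lemma~\ref{Lkey}(i).

(i) The lower bound is Lemma~\ref{Lbranch}. For the upper bound, integrate \eqref{gamma}, using $\chi(0)=1$ and $t_c\le1$. Note that the upper bound is equivalent to
\begin{equation}\label{tau}
 \tau\ge\delta^{\beta_0}.
\end{equation}

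(ii) We have $K(0)\le1$, and $K\to\infty$ as $t\nearrow t_c$ by (i). Consider the first time $t$ at which $K=k/\eta$. At this time $K'\ge0$, that is, $(\ell-1)\chi'/\chi\ge1/\delta$. By Lemma~\ref{Lkey}(ii), $q(\eta\tau)\ge k$, so whp
\[
 N_{\ge k}(t_c)\ge N_{\ge k}(t)\ge\eta\tau n.
\]
Substituting $\delta=K^{-1}\tau^{1-\ell}$ in \eqref{tau} gives $\tau\ge K^{-\alpha}$, since $\alpha=\beta_0/(1+(\ell-1)\beta_0)$. This proves (ii).

(iii) Let $\delta_0:=\eps\min\{t_c,\eta^\ell/2\}$. There is a first time $t\in[t_c-\delta_0,t_c)$ at which $\delta\chi'\ge\chi/\ell$, since otherwise $\chi\delta^{1/\ell}$ would be bounded, contrary to (i). On $[t_c-\delta_0,t]$ the product $\chi\delta$ is non-increasing, so $\tau$ is non-decreasing. By \eqref{tau}, $\tau(t)\ge\delta_0^{\beta_0}$.

By Lemma~\ref{Lkey}(ii), we may apply \eqref{sprinkle} at time $t$ with $u=\eta\tau$ and $k=\eta K$. The time required is $2\eta^{-\ell}\delta\le\eps$. Hence whp $L_1(t_c+\eps)\ge\eta\ell^{-2}\delta_0^{\beta_0}n$.
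\end{proof}

\section{Bounds on the susceptibility}\label{Ssusc}

Our aim in this section is to prove \eqref{gamma} with the values of $\gamma$ in Theorem~\ref{Tslope}. For the rules $\cD_m$ this proves that theorem, since the stated $\beta$ equals $\beta_0$. Throughout, $\ell=2m$ and $\delta=t_c-t$. We write the $\ell$ copies of $X$ as $q(U_1),\dots,q(U_\ell)$, where the $U_i$ are independent and uniform on $(0,1)$.

\begin{lemma}\label{Lquad}
For every $b>0$,
\[
 \iint_{0<u<v<1}q(u)q(v)\,u^bv^{\ell-2-b}\,du\,dv\le\frac{\chi}{\ell b\delta}.
\]
\end{lemma}

\begin{proof}
Writing the factor $q(u)$ as a mixture of indicators, it suffices to prove the inequality with this factor replaced by $\mathbf 1[u<\sigma]$ and $\chi$ replaced by $\sigma$. The left-hand side then equals
\[
 \frac1{\ell(b+1)}\int_0^1q(v)\min\{1,\sigma/v\}^{b+1}\,d(v^\ell).
\]
Now use \eqref{apriori2} and $\int_0^\infty\min\{1,\sigma/v\}^{b+1}\,dv=\sigma(b+1)/b$.
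\end{proof}

\begin{lemma}\label{Lgamma}
Inequality \eqref{gamma} holds with $\gamma=2m/(m-1)$ for $\cD_m$, and with $\gamma=2(m/(m-1))^m$ for $\cP_m$.
\end{lemma}

\begin{proof}
For $\cD_m$, each of $Y$ and $Z$ is the value of $q$ at the maximum of $m$ of the $U_i$. By Lemma~\ref{Lquad} with $b=m-1$,
\[
 \E(YZ)=2m^2\iint_{u<v}q(u)q(v)(uv)^{m-1}\,du\,dv\le\frac m{m-1}\,\frac\chi\delta.
\]

For $\cP_m$, give an offered edge whose uniform variables are $u<v$ the score $u^{1/m}v^{2-1/m}$. The probability that a score is at most $z$ is at most
\[
 2\int_0^\infty\min\{v,z^mv^{1-2m}\}\,dv=\frac m{m-1}\,z.
\]
The product $YZ$ is no larger than the product of the sizes on the edge of highest score. Hence, with $b=(m-1)/m$,
\[
 \E(YZ)\le2m\Bigl(\frac m{m-1}\Bigr)^{m-1}\iint_{u<v}q(u)q(v)\,u^bv^{\ell-2-b}\,du\,dv.
\]
By Lemma~\ref{Lquad}, this is at most $(m/(m-1))^m\chi/\delta$. Both claims now follow from \eqref{chi}.
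\end{proof}

For $\cD_2$, this gives $\gamma=4$, whereas $\beta_0<1$ requires $\gamma<3$. We improve the bound by using the fact that large components absorb small ones while they merge with each other.

\begin{lemma}\label{LD2}
For $\cD_2$, inequality \eqref{gamma} holds with $\gamma=14/5$.
\end{lemma}

\begin{proof}
Fix $t<t_c$. For $\sigma>0$, set $Q(\sigma):=\int_\sigma^\infty q(v)\,d(v^2)$ and
\[
 F(\sigma):=4\int_0^1v\min\{v,\sigma\}^2q(v)\,dv=\int_0^\sigma q(v)\,d(v^4)+2\sigma^2Q(\sigma).
\]
Then $F'(\sigma)=4\sigma Q(\sigma)$. The ratio $F(\sigma)/\sigma$ tends to $0$ at $0$ and at $\infty$. Let $\lambda$ be its maximum, and from now on let $\sigma$ be a point where the maximum is attained. Writing $q(u)$ as a mixture of indicators again,
\[
 \E(YZ)=8\iint_{u<v}uv\,q(u)q(v)\,du\,dv\le\lambda\chi.
\]
It therefore suffices to show that $\lambda\delta\le1.4$. Suppose instead that $h:=1.4/\lambda<\delta$.

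Let $k:=q(\sigma)$ and $j:=h\sigma^3k$. At the maximum, $F'(\sigma)=\lambda$, so $\sigma<1$. Also, the right derivative $4Q(\sigma)-8\sigma^2k$ of $F'$ is at most $0$. It follows that
\begin{equation}\label{opt}
 h\sigma Q(\sigma)=0.35,\qquad \frac h\sigma\int_0^\sigma q(v)\,d(v^4)=0.7,\qquad 0.175\le j\le0.7,
\end{equation}
where the last inequality holds because $q\ge k$ on $(0,\sigma)$.

For $0\le s<1$, define
\begin{gather*}
 x(s):=\sigma^{-1}\P(X_{t+hs}\ge k),\qquad w(s):=\sigma^{-1}\E(1-k/X_{t+hs})_+,\\
 r(s):=h\sigma\E\min\{Y_{t+hs},k\}.
\end{gather*}
The functions $x$ and $r$ are non-decreasing, with $x(0)\ge1$ and $r(0)=j+0.35$. Applying \eqref{apriori2} to $(q-k)_+$ and using \eqref{opt}, we get $w(0)\ge0.7-j$.

We first bound $w$ from above. Since $\sigma w=\sigma x-k\nu_{t+hs}(\sigma x)$, \eqref{apriori} gives $w\le x-j(1-s)x^4$. Take $s=0.6$, put $z:=0.4j$, and maximize over $x$. This gives
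\begin{equation}\label{ceiling}
 w(0.6)+z\le\psi(z):=z+\tfrac34(4z)^{-1/3}.
\end{equation}
The function $\psi$ is convex, with $\psi(0.07)<1.22$, $\psi(0.112)<1.1$ and $\psi(0.28)<1.1$.

For a lower bound, apply \eqref{ode} to $\phi(a)=a\mathbf 1[a\ge k]$ and to $\phi(a)=(a-k)_+$. Both are superadditive, so we may discard the event that $Y,Z<k$. Since $Y$ and $Z$ are independent and $\P(Y\ge k)=\sigma^2x^2$, we obtain
\[
 x'\ge2x^2(r-jx^2),\qquad w'\ge jx^4+2x^2(r-jx^2).
\]
Here $r-jx^2=h\sigma\E(Y\mathbf 1[Y<k])\ge0$. Put $y:=x^2-1\ge0$. Since $r\ge j+0.35$,
\begin{align*}
 y'&\ge4(1+y)^{3/2}(0.35-jy)_+,\\
 w'&\ge j(1+y)^2+2(1+y)(0.35-jy)_+.
\end{align*}
The last expression is non-decreasing in $y$. It equals $j+0.7+0.7y-jy^2$ when $jy\le0.35$.

In particular $w'\ge j+0.7$, so $w(0.6)+z\ge1.12$. If $j\ge0.28$, then $z\in[0.112,0.28]$, and this contradicts \eqref{ceiling}.

If $j<0.28$, then as long as $y\le1/2$ we have
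\[
 y'\ge1.4(1+1.5y)(1-0.8y)\ge1.4.
\]
Thus $y\ge\hat y:=\min\{1.4s,1/2\}$, and $w'\ge j+0.7+0.56\hat y$. Since $\int_0^{0.6}\hat y\,ds>0.21$, we get $w(0.6)+z>1.23$. Now $z\in[0.07,0.112]$, so this again contradicts \eqref{ceiling}.
\end{proof}

\section{The phase transition for the product rule}\label{Strans}

In this section we prove Theorem~\ref{Tslope} for $\cP_m$. Once a giant component exists, the rule prefers any edge between components of bounded size to an edge touching the giant. So even a small giant speeds up the merging of the other components.

\begin{lemma}\label{Lboost}
Consider the rule $\cP_m$, and fix $k,u,\rho>0$. Condition on $G(t)$, and suppose that $L_1(t)\ge\rho n$ and $N_{\ge k}(t)\ge un$. Then whp
\[
 L_1\Bigl(t+\frac7{ku\rho^{m-1}}\Bigr)\ge\frac{un}{2\ell^2}.
\]
\end{lemma}

\begin{proof}
Put $s:=1/(ku\rho^{m-1})$, and choose a constant $k'$ with $2(u/2)^{1-\ell}/k'\le s$. Let $W$ be a set of $\lceil un\rceil$ vertices meeting at most $un/k+O(1)$ components.

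Suppose that at least half of $W$ lies in components of size less than $k'$. With conditional probability at least $u^2\rho^{m-1}/5$, the vertices $v_1$ and $v_2$ lie in $W$ and in two distinct such components, while each other offered edge has its first end in the largest component. For large $n$ the rule then selects $v_1v_2$, which reduces the number of components meeting $W$.

This can happen at most $un/k+O(1)$ times. Hence whp at least half of $W$ lies in components of size at least $k'$ by time $t+6s$. Now apply \eqref{sprinkle} with $u/2$ and $k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tslope} for $\cP_m$]
Take $\gamma$ from Lemma~\ref{Lgamma}, and $\alpha$ and $c$ from Theorem~\ref{Texp}. For $i\ge0$, set $u_i:=c2^{-i\alpha}$ and $g_i:=u_i/(2\ell^2)$. For each $i$, whp $N_{\ge2^i}(t)\ge u_in$ for all $t\ge t_c$.

By Lemma~\ref{Lboost}, if $L_1\ge g_{i+1}n$ at a given time after $t_c$, then whp $L_1\ge g_in$ after a further time
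\[
 \frac7{2^iu_ig_{i+1}^{m-1}}\le C2^{-i(1-m\alpha)},
\]
where $C$ does not depend on $i$. Note that $m\alpha\le(\ell-1)\alpha<1$.

To start this iteration, use \eqref{sprinkle}. For any $j$, whp $L_1\ge g_jn$ at time $t_c+2^{1-j}u_j^{1-\ell}$, and this time tends to $t_c$ as $j\to\infty$. Given $i$, take $j$ large, iterate from $j$ down to $i$, and sum the geometric series. We find that whp
\[
 L_1\bigl(t_c+C'2^{-i(1-m\alpha)}\bigr)\ge g_in,
\]
where $C'$ does not depend on $i$. Taking the least $i$ with $C'2^{-i(1-m\alpha)}\le\eps$ gives the result, with
\[
 \beta=\frac\alpha{1-m\alpha}=\frac{\gamma-1}{(m-1)(\gamma+1)}.\qedhere
\]
\end{proof}

\section{The sum rule}\label{Ssum}

In this section we complete the proof of Theorem~\ref{Tsharp}. Under the sum rule, two components of size about $k$ are joined whenever the other edge touches a component a few times larger. We show that at time $t_b$ there are enough larger components at every scale.

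If $t_*=t_b$ there is nothing to prove, so assume that $t_*>t_b$. For real $s>0$, set
\[
 T(s):=\lim_{t\nearrow t_b}\P(X_t\ge s),\qquad H(s):=\int_0^sT(r)\,dr=\lim_{t\nearrow t_b}\E\min\{X_t,s\}.
\]
If $u=\P(X_t\ge s)$, then $\nu_t(u)\le u/s$. So \eqref{apriori} gives
\begin{equation}\label{third}
 T(s)\le\bigl((t_*-t_b)s\bigr)^{-1/3}.
\end{equation}

\begin{lemma}\label{LTH}
$T(s)H(s)\to\infty$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Let $\phi(x):=(x-2s)_+^2$ and $\Phi(t):=\E(\phi(X_t)/X_t)$. Since
\[
 x-4\min\{x,s\}\le\phi(x)/x\le x,
\]
we have $\Phi\le\chi\le\Phi+4H(s)$.

The increment $\phi(x+y)-\phi(x)-\phi(y)$ is at most $2xy$, and vanishes unless $x+y>2s$. An edge with $x+y>2s$ is selected only if the other edge touches a component of size at least $s$. That event has probability at most $2T(s)$. Summing over the two edges in \eqref{ode},
\[
 \Phi'\le8T(s)\chi^2\le8T(s)\bigl(\Phi+4H(s)\bigr)^2.
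\]
By Lemma~\ref{Lbranch}, $\Phi(t)\to\infty$ as $t\nearrow t_b$. Integrating, for every $t<t_b$ we get
\[
 8(t_b-t)\,T(s)\bigl(\chi(t)+4H(s)\bigr)\ge1.
\]
Let $s\to\infty$, using \eqref{third}, and then let $t\nearrow t_b$.
\end{proof}

\begin{lemma}\label{Lregular}
There are arbitrarily large integers $k$ such that
\[
 H(s)\le6T(k)k^{1/4}s^{3/4}\qquad\text{for all } s\ge k.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{LTH}, $s^{3/4}T(s)$ is unbounded. Since $T(s)=T(\lceil s\rceil)$, there are arbitrarily large integers $k_0$ that maximize $s^{3/4}T(s)$ over $(0,k_0]$. By \eqref{third}, some integer $k\ge k_0$ maximizes $s^{1/4}T(s)$ over $[k_0,\infty)$. Then $T(s)\le T(k)(k/s)^{1/4}$ for $s\ge k_0$, and hence $T(s)\le T(k)(k/s)^{3/4}$ for $s\le k$. Integrating these bounds gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsharp} for the sum rule]
Let $\omega$ be a large constant. Choose $k$ as in Lemma~\ref{Lregular}, so large that $T(s)H(s)\ge\omega$ for $s\ge k$. Put $u:=T(k)$ and $k_i:=2^ik$. Then
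\begin{equation}\label{catalyst}
 T(4k_i)\ge\frac{\omega}{H(4k_i)}\ge\frac{\omega}{17uk\,2^{3i/4}}.
\end{equation}
Let $\xi_i:=u/(8(i+1)^2)$, $u_0:=u/2$ and $u_{i+1}:=u_i-\xi_i$, so that every $u_i$ is at least $u/4$. At time $t_b$, whp $N_{\ge k_0}\ge u_0n$.

Suppose that, at some time after $t_b$, we have $N_{\ge k_i}\ge u_in$ but $N_{\ge k_{i+1}}<u_{i+1}n$. Then at least $\xi_in$ vertices lie in components with sizes in $[k_i,2k_i)$. We may also assume that $N_{\ge4k_i}\ge\frac23T(4k_i)n$, since this holds whp at time $t_b$. So with conditional probability at least $\xi_i^2T(4k_i)/2$, the vertices $v_1,v_2$ lie in distinct components with sizes in $[k_i,2k_i)$ and $x_3\ge4k_i$. In this case the rule selects $v_1v_2$, and $N_{\ge k_{i+1}}$ increases by at least $2k_i$.

Thus, once $N_{\ge k_i}\ge u_in$, whp $N_{\ge k_{i+1}}\ge u_{i+1}n$ within a further time
\[
 \frac{u}{k_i\xi_i^2T(4k_i)}\le\frac{1088(i+1)^42^{-i/4}}\omega,
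\]
where we have used \eqref{catalyst}. These times have sum at most $C/\omega$, for an absolute constant $C$. So for every $i$, whp $N_{\ge k_i}(t_b+C/\omega)\ge un/4$. Taking $i$ large and applying \eqref{sprinkle}, whp $L_1(t_b+2C/\omega)\ge un/64$. Since $\omega$ is arbitrary, the rule is sharp.
\end{proof}

\section{A counterexample}\label{Scounter}

In this section we prove Theorem~\ref{Tcounter}. The rule passes about two thirds of the mass at each dyadic scale on to the next scale, and freezes the rest. Since $2/3>1/2$, this cascade makes the susceptibility diverge in finite time. Since $(2/3)^2<1/2$, the merges that the rule cannot avoid are too rare to disturb it.

\subsection{The rule}
Let $\ell=6$, and let $B=2^J$ be a large constant. A component has \emph{level} $j$ if its size lies in $[2^j,2^{j+1})$. It is \emph{active} if it has level $J$, or has level greater than $J$ and even size. Two of the six drawn vertices form a \emph{match at level $j$} if their components are active, have level $j$ and have sizes of equal parity, and the other four vertices are isolated. The rule is as follows.
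\begin{itemize}
\item[(a)] If the ends of an offered edge form a match, select that edge. We call this a \emph{fusion}.
\item[(b)] If the first ends of two offered edges form a match at a level $j>J$, select the earlier of these edges. We call this a \emph{freezing}.
\item[(c)] If all six sizes are less than $B$, select $v_1v_2$.
\item[(d)] Otherwise, select an offered edge minimizing the larger of its two sizes.
\end{itemize}
A fusion of distinct components at level $j$ creates an active component of level $j+1$. A freezing at level $j$ creates an inactive component of level $j$, which only a step of type (d) can alter.

\subsection{The mass at each level}
For $j\ge J$ we consider the following quantities at time $t$, each divided by $n$:
\begin{itemize}
\item $T_j$, the number of vertices in components of level at least $j$;
\item $A_j$, the number of vertices in active components of level $j$;
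\item $U_j$, the number of vertices moved to level $j+1$ by fusions so far;
\item $V_j$, the total size of the level-$j$ components frozen so far, each measured just before freezing;
\item $D_j$, the number of steps of type (d) so far in which the selected edge touches a component of level at least $j$.
\end{itemize}
In the estimates below $j$ is fixed, and the errors $o_p(1)$ are uniform in $t\le2$. They come from martingales with bounded increments.

A step counted by $D_j$ requires all three offered edges to touch components of level at least $j$. Hence
\begin{equation}\label{D}
 D_j(t)\le8\int_0^tT_j^3+o_p(1).
\end{equation}
For $j>J$, a match has three possible positions in (a) and three in (b). A fusion uses both components of the match and a freezing uses one. The two components coincide with probability $O(1/n)$, so
\begin{equation}\label{UV}
 U_j=2V_j+o_p(1),\qquad j>J.
\end{equation}

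Vertices reach a level greater than $j$ in three ways. The first is a fusion at level $j$. The second is a step counted by $D_j$, which moves at most $2^{j+2}$ vertices there. The third is a freezing at a higher level, which moves one vertex and has probability at most $3T_j^2$. Thus
\begin{equation}\label{bal1}
 T_{j+1}\le U_j+2^{j+2}D_j+6T_JT_j+o_p(1),\qquad j\ge J.
\end{equation}
A step of type (d) alters at most two components of level $j$. Counting the frozen and the active vertices at this level, for $j>J$ we have
\begin{align}
 T_j-T_{j+1}&\ge V_j-2^{j+2}D_j,\label{bal2}\\
 A_j&\ge U_{j-1}-U_j-V_j-2^{j+2}D_j.\label{bal3}
\end{align}

\begin{lemma}\label{Lupper}
Let $\bar t\le2$, and let $M$ be a deterministic non-decreasing function on $[0,\bar t\,]$ such that $T_J\le M+o_p(1)$ uniformly and
\begin{equation}\label{small}
 2M(\bar t\,)+64B\int_0^{\bar t}M^2\le\frac1{300}.
\end{equation}
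Then, with $\lambda:=0.67$, for each $j\ge J$ we have $T_j\le\lambda^{j-J-1}M+o_p(1)$, uniformly on $[0,\bar t\,]$. In particular, $L_1(\bar t\,)=o_p(n)$.
\end{lemma}

\begin{proof}
The cases $j=J$ and $j=J+1$ are immediate. For $j>J$, combine \eqref{D}--\eqref{bal2} and use the monotonicity of $T_j$ in time. This gives
\[
 T_{j+1}(t)\le\Bigl(\frac23+2T_J(t)+32\cdot2^j\int_0^tT_j^2\Bigr)T_j(t)+o_p(1).
\]
Since $2\lambda^2<1$, the induction hypothesis and \eqref{small} show that the factor in brackets is at most $2/3+1/300+o_p(1)=\lambda+o_p(1)$. The last statement follows from $L_1\le\max\{2^j,nT_j\}$.
\end{proof}

\subsection{Starting the cascade}
Let $g(t):=\P(X_t\ge B)$ for $t<t_b$. A step increases $N_{\ge B}$ by at most $2B$. Hence $g$ extends to a non-decreasing Lipschitz function on $[0,t_b]$, and $T_J=g+o_p(1)$ uniformly on this interval. By Lemma~\ref{Lbranch}, $g(t_b)>0$.

Set $C_0:=200e^{24}$ and $C:=10C_0$. Let $t_1$ minimize $t+C/(Bg(t))$ over $[0,t_b]$, and put
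\[
 \mu:=g(t_1),\qquad\Delta:=\frac C{B\mu},\qquad t_2:=t_1+\frac\Delta2.
\]
By the choice of $t_1$,
\begin{equation}\label{gbound}
 g(t)\le\frac C{B(t_1+\Delta-t)},\qquad t\le\min\{t_2,t_b\}.
\end{equation}
For the same $t$, it follows that
\begin{equation}\label{gbound2}
 g(t)\le2\mu,\qquad B\int_0^tg^2\le2C\mu.
\end{equation}

\begin{lemma}\label{Lmu}
$\mu\to0$ as $B\to\infty$.
\end{lemma}

\begin{proof}
Let $G^0(t)$ be the Erd\H os--R\'enyi process formed by the edges $v_1v_2$ of all steps. Up to time $t_1$, the number of steps not of type (c) is at most $\zeta n+o_p(n)$, where $\zeta:=6\int_0^{t_1}g$. By \eqref{gbound} and $g\le1$, we have $\zeta\to0$ as $B\to\infty$.

We use the stability of the giant component; see \cite{LM} or \cite[Theorem 3.9]{BJR}. For each $\eta>0$, it gives a $c>0$ such that whp every graph obtained from $G^0(1/2+\eta)$ by deleting at most $cn$ edges has a component of size at least $cn$. If $B$ is large and $t_1\ge1/2+2\eta$, it follows that $g(1/2+\eta)\ge c$, contrary to \eqref{gbound}. So $t_1<1/2+2\eta$ for large $B$.

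Adding an edge increases $N_{\ge k}$ by at most $2k$. Hence, for fixed $k$ and large $B$, we have $\mu\le p+2k\zeta$, where $p$ is the probability that a Poisson branching process with mean $1+4\eta$ has at least $k$ particles in total. Let $B\to\infty$, then $k\to\infty$, and finally $\eta\to0$.
\end{proof}

From now on, fix $B$ so large that $C\mu\le10^{-5}$.

\begin{lemma}\label{Lcascade}
$t_b\le t_2$.
\end{lemma}

\begin{proof}
Suppose that $t_2<t_b$. By Theorem~\ref{TRW}, on $[0,t_2]$ the quantities $A_j$ and $U_j$ converge in probability to deterministic functions $a_j$ and $u_j$. Moreover, $u_j'=3\rho_1^4\sum(x+y)\rho_x\rho_y$, where the sum is over ordered pairs of active sizes of level $j$ and equal parity. Since $\rho_1'\ge-6\rho_1$ and $t_b\le1$, we have $\rho_1\ge e^{-6}$, so
\begin{equation}\label{rate}
 u_j'\ge3e^{-24}2^ja_j^2,\qquad j\ge J.
\end{equation}

Write $j=J+i$ and $\mu_i:=(5/8)^i\mu$. By \eqref{gbound2}, Lemma~\ref{Lupper} applies with $M=g$ and $\bar t=t_2$. Note that $2\lambda^3<5/8$. By \eqref{D} and \eqref{gbound2}, up to an error $o_p(1)$,
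\[
 2^{j+2}D_j(t_2)\le32\lambda^{-3}(2\lambda^3)^i\,B\int_0^{t_2}g^3\le430C\mu\,\mu_i\le\frac{\mu_i}{200}.
\]
Set $u_{J-1}:=g$. We claim that, on $[0,t_2]$,
\begin{equation}\label{active}
 a_j\ge u_{j-1}-\tfrac32u_j-\mu_i/100,\qquad j\ge J.
\end{equation}
For $j>J$ this follows from \eqref{UV} and \eqref{bal3}. For $j=J$ it follows from \eqref{bal1}, since $A_J=T_J-T_{J+1}$ and $6g^2\le24\mu^2\le\mu/200$.

Define $s_0:=t_1$ and $s_{i+1}:=s_i+C_0/(2^j\mu_i)$. Since $2^j\mu_i=(5/4)^iB\mu$, every $s_i$ is less than $t_1+5C_0/(B\mu)=t_2$. We show by induction that $u_{j-1}(s_i)\ge\mu_i$. This holds for $i=0$. Suppose that it holds for $i$, but that $u_j(s_{i+1})<\frac58\mu_i$. Then \eqref{active} gives $a_j\ge\mu_i/20$ throughout $[s_i,s_{i+1}]$. By \eqref{rate},
\[
 u_j(s_{i+1})\ge3e^{-24}C_0\mu_i/400>\mu_i,
\]
a contradiction. This completes the induction.

Consequently $\chi(t_2)\ge2^ju_{j-1}(t_2)\ge(5/4)^iB\mu$ for every $i$. This is impossible when $t_2<t_b$.
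\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcounter}]
Let $M(t):=g(t)$ for $t\le t_b$, and $M(t):=g(t_b)+2B(t-t_b)$ for $t>t_b$. Then $T_J\le M+o_p(1)$ uniformly. By Lemma~\ref{Lcascade} and \eqref{gbound2}, the left-hand side of \eqref{small} at $\bar t=t_b$ is at most $4\mu+128C\mu<1/300$. By continuity, \eqref{small} holds at $\bar t=t_b+\eps$ for some $\eps\in(0,1)$. Lemma~\ref{Lupper} now gives $L_1(t_b+\eps)=o_p(n)$.
\end{proof}

\section{Further remarks}\label{Sremarks}

The estimate \eqref{apriori} also applies to other rules that are not frugal. For example, the adjacent edge rule of D'Souza and Mitzenmacher \cite{DM} has $\ell=3$, and joins $v_1$ to whichever of $v_2,v_3$ has the smaller component. For this rule $uq(u)\le\min\{\chi,1/(\delta u)\}$, so
\[
 \chi'=4\chi\int_0^1uq(u)\,du\le4\delta^{-1}\chi(1+\log\chi).
\]
If $t_*>t_b$, this keeps $\chi$ bounded. Hence the adjacent edge rule is sharp.

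Three questions are left open. First, our counterexample uses three offered edges, and we have not decided whether every size rule with two offered edges is sharp. Second, our exponents are one-sided bounds, and are far from the numerical estimates: $\beta\approx0.086$ for the product rule \cite{G}, and $\beta\approx0.056$ for $\cD_2$ \cite{dCDGM}. Third, we do not prove that $L_1(t)/n$ converges for $t>t_c$. For the product rule, Riordan and Warnke \cite{RWu} showed that this would follow from uniqueness of the solution of an associated system of differential equations.

\end{document}
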